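\documentclass[10pt,a4paper]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Bulk and edge universality for Dyson bridges with several starting and ending points, at any temperature and for every $\beta>0$}
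\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $n$ particles of Dyson's Brownian motion with parameter $\beta>0$, conditioned to leave from $p$ given points and to arrive at $q$ given points. These are non-intersecting Brownian bridges if $\beta=2$, and the eigenvalues of a real symmetric matrix bridge if $\beta=1$. We work under the connectivity assumption of Delvaux and Kuijlaars. For every $\beta>0$ and every temperature we prove that the empirical distribution converges at the rate $n^{-1+o(1)}$ to a limit given by a rational curve, that the local limits are $\mathrm{Sine}_\beta$ in the bulk and $\mathrm{Airy}_\beta$ at regular edges, and that the top path has Tracy--Widom fluctuations around a deterministic point. The proof uses neither a determinantal structure nor log-concavity of the path measure, both of which are lost for $\beta<2$. It combines loop equations for the Dunkl process with a maximum principle for the destination of a tagged particle.
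\end{abstract}

\section{Introduction}

Dyson's Brownian motion is a system of $n$ diffusing particles on the line with logarithmic repulsion of strength $\beta$. We are interested in its bridges, for which the particles are gathered in $p$ points at time $0$ and in $q$ points at time $1$. If $p=1$ or $q=1$, a change of time turns the bridge into an unconditioned process. That case is well understood: see \cite{BK} for $\beta=2$, and \cite{HXX} and its references for general $\beta$. For $p,q\ge2$ one has to solve a boundary value problem.

For $\beta=2$ the particles are non-intersecting Brownian motions, which are described by a Riemann--Hilbert problem of size $p+q$ \cite{DaK}. After the study of symmetric cases with $p=q=2$ in \cite{DKV}, Delvaux and Kuijlaars \cite{DK} analysed this problem for general $p$ and $q$ at sufficiently low temperature. They found the limiting distribution from a graph-based equilibrium problem, and they pointed out that their analysis also gives the sine and Airy kernels. Still for $\beta=2$, a law of large numbers for general endpoints follows from \cite{GZ,G}. Local statistics were obtained under regularity assumptions by Huang \cite{H} at the edge, and by Aggarwal and Huang \cite{AH1} in the bulk.

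Other values of $\beta$ are harder. Formally the paths are ordered Brownian bridges with the weight
\[
\exp\Big(-\frac{\beta-2}{2n}\int_0^1\sum_{i<j}\frac{dt}{(x_i(t)-x_j(t))^2}\Big).
\]
The determinants are lost as soon as $\beta\neq2$. For $\beta<2$ the weight is attractive, and log-concavity and monotone couplings are lost too. This includes real symmetric matrices. The results that we know of there are large deviation estimates \cite{GZ,HM}, which do not locate an edge on the scale $n^{-2/3}$ of its fluctuations.

The aim of this paper is to prove bulk and edge universality in the setting of \cite{DK}, at all temperatures and for all $\beta>0$.

\section{Statement of results}

\subsection{Assumptions}

Let $p,q\ge2$, and fix points $a_1>\dots>a_p$ and $b_1>\dots>b_q$. We let $n_k$ paths leave from $a_k$ and $m_l$ paths arrive at $b_l$, where
\[
n_k=n\sigma_k+O(1),\qquad m_l=n\tau_l+O(1),\qquad \sigma_k,\tau_l>0,\qquad \sum_k\sigma_k=\sum_l\tau_l=1.
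\]
The vectors $\mathbf a,\mathbf b\in\R^n$ list the endpoints with these multiplicities.

\begin{assumption}\label{ass}
For all $k<p$ and $l<q$ we have $\sigma_1+\dots+\sigma_k\ne\tau_1+\dots+\tau_l$.
\end{assumption}

This is the condition, imposed in \cite{DK}, that the bipartite graph of transition numbers is connected.

\subsection{Dyson bridges}

Dyson's Brownian motion at temperature $T$ is given by
\[
dx_i=\sqrt{\frac{2T}{\beta n}}\,dW_i+\frac Tn\sum_{j\ne i}\frac{dt}{x_i-x_j},
\]
with reflection at collisions if $\beta<1$. Dividing all positions by $\sqrt T$ reduces to $T=1$. Since the $a_k$ and $b_l$ are arbitrary, we put $T=1$ without losing any temperature.

The transition density $p_t(x,y)$ with respect to $w(y)\,dy$, where $w(y)=\prod_{i<j}|y_i-y_j|^\beta$, is smooth and positive; see Section~\ref{sec:dunkl}. The \emph{Dyson bridge} is the corresponding Markov bridge $x_1(t)\ge\dots\ge x_n(t)$ from $\mathbf a$ to $\mathbf b$. At time $t\in(0,1)$ its density is proportional to $p_t(\mathbf a,x)p_{1-t}(x,\mathbf b)w(x)$.

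\subsection{The limiting distribution}

We write $\HH$ for the upper half-plane and $\|\cdot\|_r$ for the $L^r$ norm of a random variable.

\begin{theorem}\label{thm:global}
Let Assumption~\ref{ass} hold. There are real rational functions
\begin{equation}\label{param}
u(\zeta)=u_\infty+\sum_{l=1}^q\frac{\mathsf r_l}{\zeta-\xi_l^+},\qquad
v(\zeta)=v_\infty-\sum_{k=1}^p\frac{\mathsf s_k}{\zeta-\xi_k^-},
\end{equation}
with $\mathsf r_l,\mathsf s_k>0$ and $\xi_1^-<\dots<\xi_p^-<\xi_q^+<\dots<\xi_1^+$, such that
\begin{equation}\label{param2}
u(\xi_k^-)=a_k,\qquad v(\xi_l^+)=b_l,\qquad -\mathsf s_ku'(\xi_k^-)=\sigma_k,\qquad \mathsf r_lv'(\xi_l^+)=\tau_l,
\end{equation}
and such that the following holds for all $t\in(0,1)$ and all $\beta>0$.
\begin{enumerate}
\item[\rm(a)] Put $z_t=(1-t)u+tv$. For real $x$, the equation $z_t(\zeta)=x$ has at most one solution in $\HH$. Let $\rho_t(x)=\frac1\pi\Im(v(\zeta)-u(\zeta))$ if there is one, and $\rho_t(x)=0$ otherwise. Then $\rho_t$ is a probability density.
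\item[\rm(b)] For all $f\in C_c^\infty(\R)$, $r\ge1$ and $\gamma>0$ there is $C$ such that
\[
\Big\|\sum_{i=1}^nf(x_i(t))-n\int f(x)\rho_t(x)\,dx\Big\|_r\le Cn^\gamma.
\]
\end{enumerate}
\end{theorem}

The limit does not depend on $\beta$. At low temperature it is therefore given, for every $\beta$, by the vector equilibrium problem of \cite{DK}.

\subsection{Local statistics}

We use the process $\mathrm{Sine}_\beta$ of \cite{VV} with intensity $1/\pi$. We use the process $\mathrm{Airy}_\beta$ of \cite{RRV} with its points extending to $-\infty$, so that its top point has the Tracy--Widom law $\mathrm{TW}_\beta$. Point processes converge in distribution for the vague topology. Assumption~\ref{ass} is in force and $\beta>0$ is arbitrary.

\begin{theorem}\label{thm:bulk}
If $t\in(0,1)$ and $\rho_t(E)>0$, then the points $\pi n\rho_t(E)(x_i(t)-E)$ converge to $\mathrm{Sine}_\beta$.
\end{theorem}

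\begin{theorem}\label{thm:edge}
\begin{enumerate}
\item[\rm(a)] For all but finitely many $t\in(0,1)$, the following holds at every right endpoint $E$ of an interval of $\supp\rho_t$. There is $c_E>0$ with $\pi\rho_t(x)\sim c_E\sqrt{E-x}$ as $x\uparrow E$, and the points $(c_En)^{2/3}(x_i(t)-E)$ converge to $\mathrm{Airy}_\beta$.
\item[\rm(b)] For $E=\max\supp\rho_t$ this holds at every $t\in(0,1)$. Moreover, any fixed number of top points converge jointly. In particular
\[
(c_En)^{2/3}(x_1(t)-E)\to\mathrm{TW}_\beta\qquad\text{in distribution.}
\]
\end{enumerate}
\end{theorem}

The statements for left endpoints and for the bottom path follow by reflection.

\begin{remark}
For $\beta=1$ the $x_i(t)$ are the eigenvalues of
\[
(1-t)\,\mathrm{diag}(\mathbf a)+t\,O\,\mathrm{diag}(\mathbf b)O^T+\sqrt{t(1-t)}\,G.
\]
Here $G$ is a GOE matrix with limiting spectrum $[-2,2]$. The orthogonal matrix $O$ is independent of $G$, and its Haar density is proportional to $\exp(\frac n2\operatorname{Tr}\mathrm{diag}(\mathbf a)O\,\mathrm{diag}(\mathbf b)O^T)$. See \cite{G}, and \cite{Ko} for $\beta=2$. Our theorems give GOE statistics for this model at any coupling.
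\end{remark}

\begin{remark}
We do not identify the local limits at cusps, where \cite{DK} expects a Pearcey transition for $\beta=2$. Disconnected graphs and non-atomic boundary data are not treated either. The times at which cusps occur are included in Theorems~\ref{thm:global}, \ref{thm:bulk} and \ref{thm:edge}(b).
\end{remark}

\subsection{About the proofs}

Dyson's Brownian motion is the unlabelled version of the Dunkl process, in which the particles also exchange labels. Each label has an origin $a_k$ and a destination $b_l$. Integration by parts gives an approximate polynomial factorization, and this expresses the distribution at every time through the $p\times q$ matrix $\Pi$ of frequencies of origins and destinations.

The main problem is to control the $(p-1)(q-1)$ free entries of $\Pi$. They correspond to the nodes of the limiting curve. An error at a node produces a pole of the Cauchy transform inside the bulk at a suitable time. We exclude this pole by a maximum principle for the conditional law of the destination of a label. It is the positivity of the exchange rates, valid for all $\beta$, that replaces convexity.

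Several ingredients have a history. Dunkl equations and loop equations for general $\beta$ angular integrals were derived in \cite{BE,BEMP}, and the description of a spectral curve by a mixed resolvent comes from the two-matrix model \cite{Ey}. The underlying complex Burgers equation is due to Matytsin \cite{Ma}, and rational parametrizations of limit shapes appear in \cite{KO}. Parabolic estimates for the kernel $(x_i-x_j)^{-2}$ were introduced in \cite{EY}. The moment inequality in Lemma~\ref{lem:quad} follows \cite{BMP}. The local limits are identified by the characterization theorems of Bourgade and Huang \cite{BH} and Riabov \cite{Ri}.

\subsection{Outline of the rest of the paper}

Section~\ref{sec:lab} introduces the labelled process, and Section~\ref{sec:curve} the limiting curve. The maximum principle is proved in Section~\ref{sec:local}. It leads to Theorem~\ref{thm:global} in Section~\ref{sec:boot}, and to Theorems~\ref{thm:bulk} and \ref{thm:edge} in Section~\ref{sec:univ}.

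Throughout, $\theta=\beta/2$ and $\eta=\Im z>0$. Estimates are uniform for bounded $z$ and for times in compact subsets of $(0,1)$. Divided differences are written $f[x,y]$ and $f[x,x,y]=\partial_xf[x,y]$.

\section{The labelled process}\label{sec:lab}

\subsection{The Dunkl kernel}\label{sec:dunkl}

Let $s_{ij}$ exchange two coordinates. The Dunkl operators are
\[
D_if=\partial_if+\theta\sum_{j\ne i}\frac{f-f\circ s_{ij}}{y_i-y_j}.
\]
We use the following facts, which hold for all $\theta>0$ \cite{R1,R2,RV}. The $D_i$ are antisymmetric in $L^2(w)$, and
\[
\Delta_D:=\sum_iD_i^2=\Delta+2\theta\sum_{i<j}\Big(\frac{\partial_i-\partial_j}{y_i-y_j}+\frac{s_{ij}-1}{(y_i-y_j)^2}\Big).
\]
The Dunkl kernel $\mathsf E(x,y)$ is symmetric, is invariant under simultaneous permutations, and satisfies $\mathsf E(cx,y)=\mathsf E(x,cy)$ and $D_i\mathsf E(\cdot,y)=y_i\mathsf E(\cdot,y)$. As a function of $x$, it is the Laplace transform of a probability measure on the convex hull of the permutations of $y$. With a suitable constant $c_t$,
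\[
\Gamma_t(x,y)=c_t\,e^{-\theta n(|x|^2+|y|^2)/(2t)}\,\mathsf E(\theta nx/t,y)
\]
is the transition density, with respect to $w$, of the Markov semigroup generated by $\Delta_D/(2\theta n)$. We have $p_t(x,y)=\sum_{\sigma\in S_n}\Gamma_t(x,\sigma y)$. Acting on $y$,
\begin{equation}\label{DGamma}
D_i\Gamma_t(x,y)=\theta n\,\frac{x_i-y_i}t\,\Gamma_t(x,y).
\end{equation}

Let $A$ and $B$ range over the rearrangements of $\mathbf a$ and $\mathbf b$. For $0<t_1<\dots<t_j<1$, give $(A,y(t_1),\dots,y(t_j),B)$ the law proportional to
\[
\Gamma_{t_1}(A,y(t_1))\,w(y(t_1))\,\Gamma_{t_2-t_1}(y(t_1),y(t_2))\cdots w(y(t_j))\,\Gamma_{1-t_j}(y(t_j),B).
\]
This is an exchangeable Markov process, and the decreasing rearrangement of $y(t)$ is the Dyson bridge. We write $\langle\cdot\rangle_t$ for the conditional expectation given $y(t)$. Define
\[
\nu_k^-=\frac1n\sum_{A_i=a_k}\delta_{y_i(t)},\qquad
\nu_l^+=\frac1n\sum_{B_i=b_l}\delta_{y_i(t)},\qquad
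\Pi_{kl}=\frac1n\#\{i:A_i=a_k,\ B_i=b_l\}.
\]
The empirical measure is $\mu=\sum_k\nu_k^-=\sum_l\nu_l^+$. The Cauchy transforms $\int(z-y)^{-1}d\nu(y)$ of $\nu_k^-$, $\nu_l^+$ and $\mu$ are denoted by $C_k^-$, $C_l^+$ and $m$. They are functions of $(t,z)$. Time reversal exchanges the signs $\pm$.

\subsection{Loop equations}

For $F(y,a,b)$ smooth in $y$ with bounded derivatives, put $F_i=F(y_i,A_i,B_i)$, where $y=y(t)$, and
\[
\cS_t(F)=\frac1n\sum_iF_i\Big(\frac{A_i-y_i}t+\frac{B_i-y_i}{1-t}\Big)
+\frac1{n^2}\sum_{i,j}F(\cdot,A_i,B_j)[y_i,y_j].
\]
We write $\cS_{kl}(t,z)$ for the case $F=1_{a=a_k}1_{b=b_l}/(z-y)$. In that case the double sum equals $C_k^-C_l^+$.

\begin{lemma}\label{lem:loop}
\begin{enumerate}
\item[\rm(a)] Let $\phi$ be smooth and symmetric with polynomially bounded derivatives, let $s\in(0,1)$, and put $\lambda=\min(\frac st,\frac{1-s}{1-t})$. Then, with $\phi$ evaluated at $y(s)$,
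\begin{equation}\label{loop}
\E[\cS_t(F)\phi]=-\frac1{\theta n^2}\,\E\sum_i\big[(1-\theta)F_i'\,\phi+\lambda F_i\,\partial_i\phi\big].
\end{equation}
\item[\rm(b)] There is an absolute constant $K_0$ with $\|\cS_{kl}(t,z)\|_r\le C_r\eta^{-K_0}n^{-1/2}$ for all $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let first $s=t$. Apply the antisymmetry of $D_i$ to $\Gamma_t(A,y)$ and $fG$, where $f=F_i\phi$ and $G=\Gamma_{1-t}(y,B)$. Use \eqref{DGamma} and
\[
D_i(fG)=fD_iG+(\partial_if)G+\theta\sum_{j\ne i}\frac{f-f\circ s_{ij}}{y_i-y_j}\,G\circ s_{ij}.
\]
Sum over $i$, $A$ and $B$. Since $G(s_{ij}y,B)=G(y,s_{ij}B)$, we can substitute $s_{ij}B$ for $B$ in the $j$th term. This gives \eqref{loop}.

For $s>t$, take $f=F_i$ and $G=\int\Gamma_{s-t}(y,y')\phi(y')\Gamma_{1-s}(y',B)w(y')\,dy'$. Antisymmetry in $y'$ shows that $\theta n(\frac{y_i-y_i'}{s-t}+\frac{B_i-y_i'}{1-s})\phi+\partial_i\phi$ has integral zero against the two kernels. With \eqref{DGamma} this gives
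\[
D_iG=\theta n\frac{B_i-y_i}{1-t}G+\frac{1-s}{1-t}\int\Gamma_{s-t}(y,y')\,\partial_i\phi(y')\,\Gamma_{1-s}(y',B)w(y')\,dy',
\]
and the rest is unchanged. The case $s<t$ follows by time reversal.

(b) Write $\cS=\cS_{kl}$, and repeat the computation for $s=t$ with $\phi=\cS^{r-1}\bar\cS^r$, which now depends on the labels. We have $|\cS|\le C\eta^{-2}$ and $|\partial_i\cS|\le C\eta^{-3}/n$. Exchanging $B_i$ and $B_j$ changes $\cS$ by $O(\eta^{-2}/n)$. Exchanging $y_i$ and $y_j$ changes it by $O(\eta^{-3}\min(1,|y_i-y_j|)/n)$. Hence $\E|\cS|^{2r}\le C\eta^{-5}n^{-1}\E(|\cS|+\eta^{-3}/n)^{2r-2}$, which implies (b).
\end{proof}

Let $L(t,z)$ be the line $(1-t)u+tv=z$ in $\mathbb C^2$, and put
\[
H=1-\sum_{k,l}\frac{\Pi_{kl}}{(u-a_k)(v-b_l)},\quad
H^-=1-t\sum_k\frac{C_k^-}{u-a_k},\quad
H^+=1-(1-t)\sum_l\frac{C_l^+}{v-b_l}.
\]
On $L(t,z)$ we have $(1-t)A_i+tB_i-y_i=(z-y_i)-(1-t)(u-A_i)-t(v-B_i)$. Therefore
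\begin{equation}\label{fact}
H^-H^+-H=t(1-t)\sum_{k,l}\frac{\cS_{kl}(t,z)}{(u-a_k)(v-b_l)}\qquad\text{on }L(t,z).
\end{equation}
Multiplying $H$, $H^-$, $H^+$ by their denominators $\prod(u-a_k)\prod(v-b_l)$, $\prod(u-a_k)$, $\prod(v-b_l)$ gives polynomials $Q(u,v)$, $Q^-(u)$, $Q^+(v)$. The last two are monic, of degrees $p$ and $q$.

\subsection{Label probabilities}

Define
\[
P_{il}^+=\PP(B_i=b_l\mid y(t)),\qquad g_i^+=\sum_lb_lP_{il}^+,
\]
and similarly $P_{ik}^-$ and $g_i^-$. By the Laplace representation of $\mathsf E$, these are smooth functions of $y$ with bounded derivatives.

Let $h=\sum_B\Gamma_{1-t}(y,B)$. By \eqref{DGamma}, $\partial_i\log h=\theta n(g_i^+-y_i)/(1-t)$. The function $\log\sum_B\mathsf E(\cdot,B)$ is convex and symmetric, so
\begin{equation}\label{mono}
(g_i^+-g_j^+)(y_i-y_j)\ge0.
\end{equation}
The generator of the bridge is
\[
\cG=\frac{\Delta}{2\theta n}+\sum_i\Big(\frac1n\sum_{j\ne i}\frac1{y_i-y_j}+\frac{g_i^+-y_i}{1-t}\Big)\partial_i.
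\]
That is, $\frac d{dt}\E\Psi=\E(\partial_t+\cG)\Psi$ for smooth symmetric $\Psi(t,y)$ with polynomially bounded derivatives, and the same holds conditionally on the past. For a permutation equivariant family $(f_i)$ we put
\begin{equation}\label{K}
\cK f_i=h^{-1}\Big(\partial_t+\frac{\Delta_D}{2\theta n}\Big)(hf_i)
=(\partial_t+\cG)f_i+\frac1n\sum_{j\ne i}\frac{f_j-f_i}{(y_i-y_j)^2}.
\end{equation}

\begin{lemma}\label{lem:K}
For smooth $f(t,y)$ and $\chi(y)$,
\begin{align*}
\cK[f(t,y_i)]&=\partial_tf+\frac{g_i^+-y_i}{1-t}f'+\int f[y_i,y_i,\cdot]\,d\mu+O(\|f''\|_\infty/n),\\
\cK[\chi(y_i)P_{il}^+]&=\frac{b_l-y_i}{1-t}\chi'(y_i)P_{il}^++\int\chi[y_i,y_i,\cdot]\,d\langle\nu_l^+\rangle_t+O(\|\chi''\|_\infty/n).
\end{align*}
\end{lemma}

\begin{proof}
The formula for $\Delta_D$ gives
\[
\Delta_D(\chi(y_i)G)=\chi\Delta_DG+2\chi'D_iG+\chi''G+2\theta\sum_{j\ne i}\chi[y_i,y_i,y_j]\,G\circ s_{ij}.
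\]
Apply this to $G=h$ and $G=hP_{il}^+$. Both are annihilated by $\partial_t+\Delta_D/(2\theta n)$, and $D_iG$ is given by \eqref{DGamma}.
\end{proof}

\section{The limiting curve}\label{sec:curve}

\subsection{A first concentration estimate}

\begin{lemma}\label{lem:crude}
For each $t$ there is a deterministic $x^\circ\in\R^n$, independent of $\beta$, such that $\|\,n^{-1/2}|x(t)-x^\circ|\,\|_r\le C_rn^{-1/5}$ for all $r$.
\end{lemma}

\begin{proof}
We first claim that, for a function $\Xi$ that does not depend on $\theta$,
\begin{equation}\label{theta}
\log\sum_{\sigma\in S_n}\mathsf E(\theta nx/t,\sigma\mathbf a)=\theta\,\Xi(x)+O\big((n^{3/2}+n|x|)\log n\big).
\end{equation}
Let $e_\sigma(s)=\mathsf E(s\theta nx/t,\sigma\mathbf a)$. The eigenvalue equations for $\mathsf E$ give
\[
se'(s)=\theta\,\mathsf H(s)e(s),\qquad \mathsf H(s)=s\mathsf V+\sum_{i<j}(s_{ij}-1).
\]
Here $\mathsf V$ is diagonal with entries $n\,x\cdot\sigma\mathbf a/t$, which are bounded by $\omega=Cn^{3/2}|x|$. The matrix $\mathsf H(s)$ is symmetric, has non-negative off-diagonal entries, and does not depend on $\theta$.

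At $s=n^{-1/2}$ we have $e_\sigma=e^{O(n|x|)}$. Divide $[n^{-1/2},1]$ into $\lceil\sqrt n\,\rceil$ intervals of equal logarithmic length $\ell$, and freeze $s$ on each of them. By the comparison principle for such systems, this changes $e_\sigma(1)$ by a factor $e^{O(\ell\omega)}$.

Let $\lambda$ be the top eigenvalue of a frozen matrix $\mathsf H$, so that $|\lambda|\le\omega+n^2$. All entries of $e^{\theta\ell\mathsf H}$ are at most $e^{\theta\ell\lambda}$. Some diagonal entry of $e^{(\theta\ell-2/n)\mathsf H}$ is at least $e^{(\theta\ell-2/n)\lambda}/n!$. Every entry of $e^{\mathsf H/n}$ is at least $e^{-\omega/n-n}n^{-2n}$, since every permutation is a product of fewer than $n$ transpositions. So all entries of $e^{\theta\ell\mathsf H}$ are $e^{\theta\ell\lambda+O(\omega/n+n\log n)}$. Multiplying these matrices proves \eqref{theta}.

Let $e^{-U}$ be the density of $x(t)$ for $\beta=2$. By \eqref{theta} and its analogue for $\mathbf b$, the density for general $\beta$ is proportional to $\exp(-\theta U+O((n^{3/2}+n|x|)\log n))$.

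For $\theta=1$, the product of $\prod_{i<j}(x_i-x_j)$ and $\sum_\sigma\mathsf E(x,\sigma\mathbf a)$ is a constant times the integral of an exponential over the Gelfand--Tsetlin polytope with top row $x$ \cite{Bar}. It is log-concave by Pr\'ekopa's theorem. Hence $U-2n|x|^2$ is convex. Let $x^\circ$ minimize $U$. The relation $x^\circ\cdot\nabla U(x^\circ)=0$ gives $|x^\circ|\le C\sqrt n$.

By Gaussian concentration, the measure proportional to $e^{-\theta U}$ gives mass at most $e^{-cnR^2}$ to $\{|x-x^\circ|>R\}$ for $R\ge C$. For $R\ge n^{3/10}$ this dominates the error term, and the lemma follows.
\end{proof}

For $\beta=2$ it is known that $\mu$ converges weakly in probability to a deterministic measure $\mu^*$ at each time $t$; see \cite{GZ,G}, or \cite[Lemma 10.1]{AH2} for this form. By Lemma~\ref{lem:crude} the same holds for all $\beta$, with the same limit.

\subsection{The limit of the factorization}

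\begin{lemma}\label{lem:Pi}
We have $\|\Pi-\E\Pi\|_r\le C_rn^{-1/5}$. The matrix $\Pi$ and the measures $\nu_k^-$, $\nu_l^+$ converge in probability to deterministic limits, which do not depend on $\beta$ and are marked by a star. The functions $C^{\pm*}$ are continuous in $t$, and
\begin{equation}\label{fact*}
Q^{-*}Q^{+*}=Q^*\qquad\text{on }L(t,z),\quad z\in\HH.
\end{equation}
\end{lemma}

\begin{proof}
Take $R$ large, $t\in[\frac13,\frac23]$ and $z\in i[R^2,2R^2]$. Integrate the logarithm of \eqref{fact} over the circle $|u|=R$ in $L(t,z)$. The function $\log H^+$ is analytic inside, so
\[
m(t,z)=M(\Pi;t,z)+O\big(\max|\cS_{kl}|\big),\qquad M(\Pi;t,z)=-\frac1{2\pi it}\oint\log H\,du.
\]
The integral $\frac1{2\pi it}\oint du$ maps $u^{-j-1}v^{-k-1}$ to $\binom{j+k}j(1-t)^jt^kz^{-j-k-1}$. So it is injective on series in these monomials.

Now $\log H-\log H'=(H-H')\int_0^1(H'+s(H-H'))^{-1}ds$. Thus $M(\Pi)-M(\Pi')$ is the image of $\Pi-\Pi'$ under an injective linear map that depends continuously on $(\Pi,\Pi')$. By compactness there are finitely many $(t,z)$ such that $|\Pi-\Pi'|\le C\max|M(\Pi;t,z)-M(\Pi';t,z)|$ for all probability matrices. The claims on $\Pi$ now follow from Lemmas~\ref{lem:loop}(b) and \ref{lem:crude} and the convergence of $m$.

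Any limit in law of $(\nu^-,\nu^+)$ satisfies \eqref{fact*}. For large $\eta$, the roots of $Q^-$ are near the $a_k$, while those of $Q^+$ correspond to large $u$. So \eqref{fact*} determines both factors for large $\eta$, continuously in $t$. Analytic continuation and Montel's theorem extend this to all $z\in\HH$.
\end{proof}

In the rest of this section we deal with the limit only, and we omit the stars.

\subsection{Rational parametrization}

\begin{proposition}\label{prop:curve}
The curve $Q=0$ is irreducible and has a birational parametrization \eqref{param}--\eqref{param2}. Theorem~\ref{thm:global}(a) holds, and $\mu=\rho_t\,dx$. For $z\in\HH$, the solutions of $z_t(\zeta)=z$ in the upper half-plane give the roots of $Q^-$, and those in the lower half-plane give the roots of $Q^+$.
\end{proposition}

\begin{proof}
In $\mathbb P^1\times\mathbb P^1$, the points at infinity of the curve are the smooth points $(a_k,\infty)$ and $(\infty,b_l)$. Near them $v\sim\sigma_k/(u-a_k)$ and $v-b_l\sim\tau_l/u$, respectively. So $Q$ is square-free, each component is real, and no component is a line.

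\emph{Step 1: $Q$ has no zeros in $\HH^2$.} Suppose it has. Since no component is a line, there is a smooth zero $(u,v)\in\HH^2$ with a non-real tangent direction. For each $t$, the restriction of $H$ to $L(t,(1-t)u+tv)$ then has a simple zero at this point. By \eqref{fact*}, exactly one of $H^-$ and $H^+$ vanishes there, and by continuity it is the same one for all $t\in(0,1)$. But $H^-\to1$ as $t\to0$ and $H^+\to1$ as $t\to1$, which is a contradiction.

By conjugation and the open mapping theorem, at each point of the curve either $u$ and $v$ are both real, or $\Im u\cdot\Im v<0$. For $z\in\HH$ the roots $u_j$ of $Q^-$ are therefore never real. For large imaginary $z$ they equal $a_j+t\sigma_j/z+O(z^{-2})$. So $\Im u_j<0$ for all $z\in\HH$. Likewise the roots of $Q^+$ have $\Im v<0$, and so on $L(t,z)$ we have
\begin{equation}\label{sep}
\Im u<0\ \text{ at the roots of }Q^-,\qquad \Im u>\eta\ \text{ at the roots of }Q^+.
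\end{equation}
These roots are bounded for bounded $z$, and $tm=\sum_j(u_j-a_j)$. The limit points of $Q^-$ as $z\to x\in\R$ form a connected set of monic divisors of a fixed polynomial. So $Q^-$ extends continuously to real $z$, and $\mu$ has a continuous density $\rho$.

\emph{Step 2: for real $z=x$, $Q^-$ has at most one non-real root.} Consider $\E\sum_l\cS_{kl}\to0$. As $A$ and $B$ are independent given $y(t)$, we may replace $B_i$ by $g_i^+$ in it. By \eqref{mono}, $g_i^+$ is the value at $y_i$ of a bounded non-decreasing random function. We pass to a subsequence on which this function converges in law, by Helly's theorem. Since the limit $\nu_k^-$ is deterministic and absolutely continuous, we get
\[
\int\frac{a_k/t-\varphi(y)}{z-y}\,d\nu_k^-(y)+C_k^-(z)m(z)=0,
\]
with a real, locally bounded function $\varphi$ that does not depend on $k$.

Write $d\nu_k^-=P_k\,d\mu$, and take imaginary parts of boundary values. At almost every $x$ with $\rho(x)>0$ we find $tC_k^-=P_k(\omega-a_k)$, where $\omega=t(\varphi-\Re m-i\pi\rho)$. As $\sum_kP_k=1$, this gives
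\[
H^-=(u-\omega)\sum_k\frac{P_k}{u-a_k}.
\]
Since $P_k\ge0$, the roots of $Q^-$ other than $\omega$ are real. If $\rho(x)=0$, the roots have a real sum and $\Im u_j\le0$, so all are real. Having two non-real roots is an open condition on $x$, so it never happens.

\emph{Step 3: topology.} Let $\Sigma$ be the normalization of the curve, and let $\Sigma_+$ be the part where $\Im u<0<\Im v$. Each point of $\Sigma_+$ lies on exactly one line $L(t,x)$ with $t\in(0,1)$ and $x\in\R$. By \eqref{sep} and Step 2, the resulting continuous map $\Phi:\Sigma_+\to(0,1)\times\R$ is injective. Hence it is an embedding. The expansions at infinity show that $\Phi\to(0,a_k)$ at $(a_k,\infty)$ and $\Phi\to(1,b_l)$ at $(\infty,b_l)$.

Each component of $\Sigma$ is divided into two halves by its real ovals. The half in $\Sigma_+$ is planar, because of $\Phi$. The functions $u$ and $v$ are unramified on the ovals, so they map each oval onto $\R\cup\{\infty\}$. Thus each oval contains a point $(a_k,\infty)$ and a point $(\infty,b_l)$.

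If a component had two ovals, a simple closed curve separating them would be mapped to a Jordan curve in the open strip. One of its two sides would be mapped to the interior of the Jordan curve, and this side would still accumulate at $t=0$. That is impossible. So each component is a sphere with one oval.

The images of different components are disjoint connected sets that join $t=0$ to $t=1$, so they are ordered from top to bottom. The top one contains the points at infinity belonging to $a_1,\dots,a_k$ and $b_1,\dots,b_l$, for some $k$ and $l$. The residue theorem for $v\,du$ gives $\sigma_1+\dots+\sigma_k=\tau_1+\dots+\tau_l$. By Assumption~\ref{ass} there is only one component. We identify $\Sigma_+$ with $\HH$. Then $v$ and $-u$ are rational maps of $\HH$ to itself.

Suppose two poles of $v$ and two poles of $u$ alternate on the real circle. Then we can join the former to the latter by disjoint arcs in $\HH$, in both possible pairings. But disjoint crossings of the strip preserve the order of their endpoints, a contradiction. So the poles of $v$ are consecutive, and we may place them to the left of those of $u$. Since $u$ decreases and $v$ increases between poles, we obtain \eqref{param} with the stated order. The behaviour at infinity gives \eqref{param2}. Finally, $\pi\rho=-\Im m=-\Im u(\zeta)/t=\Im(v(\zeta)-u(\zeta))$ when $\Phi(\zeta)=(t,x)$.
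\end{proof}

\subsection{Nodes}

Let $I_k=(\xi_k^-,\xi_{k+1}^-)$ for $k<p$ and $J_l=(\xi_{l+1}^+,\xi_l^+)$ for $l<q$. On $I_k$, the function $v$ increases from $-\infty$ to $\infty$ and $a_{k+1}<u<a_k$. On $J_l$, the function $u$ decreases from $\infty$ to $-\infty$ and $b_{l+1}<v<b_l$. So the images of $I_k$ and $J_l$ meet in a point $N_{kl}$, which we call a node.

The equation $z_t(\zeta)=x$ has degree $p+q$, and it has a solution in each of these $p+q-2$ intervals. We call $(t,x)$ a \emph{bulk point} if $\rho_t(x)>0$. Then two solutions are non-real, so each interval contains exactly one solution, which is simple. At this solution $z_t'>0$ in $I_k$ and $z_t'<0$ in $J_l$. Hence the solutions in the $I_k$ belong to $Q^-$, and those in the $J_l$ belong to $Q^+$.

\begin{lemma}\label{lem:nodes}
\begin{enumerate}
\item[\rm(a)] Let $(d_{kl})$ have zero row and column sums. If $\sum d_{kl}/((u-a_k)(v-b_l))$ vanishes at all nodes, then $d=0$.
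\item[\rm(b)] For each node there is a bulk point $(t_{kl},x_{kl})$ such that $L(t_{kl},x_{kl})$ contains $N_{kl}$ and no other singular point of the curve.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The numerator has degree at most $p-2$ in $u$ and $q-2$ in $v$. As a function of $\zeta$ it has degree at most $(p-2)q+(q-2)p$, and it has $2(p-1)(q-1)$ zeros. So it vanishes on the irreducible curve, and hence identically.

(b) Let $N_{kl}=(u_0,v_0)$. The segment from $(0,u_0)$ to $(1,v_0)$ separates $(0,a_k)$ from $(0,a_{k+1})$. So it meets the open connected set $\Phi(\HH)$ of bulk points. Each of the finitely many other singular points excludes at most one point of the segment.
\end{proof}

\subsection{Bulk points and regular edges}

If $E$ is an endpoint of $\supp\rho_t$, then $z_t-E$ has a multiple real zero. We call $(t,E)$ a \emph{regular edge} if this zero is double, all other zeros are simple, and $L(t,E)$ contains no singular point. An irreducible plane curve that is not a line has finitely many inflectional tangents, bitangents, and tangents through its singular points. So for all but finitely many $t$, all edges are regular.

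The top edge is always regular. Indeed, on the real arc from $\xi_1^+$ through $\infty$ to $\xi_1^-$ we have $u>a_1$ and $v>b_1$, and $z_t$ tends to $+\infty$ at both ends. Let $E$ be its minimum. For $x\ge E$ this arc carries two solutions of $z_t=x$, counted with multiplicity, so each $I_k$ and $J_l$ carries one simple solution. Hence $E=\max\supp\rho_t$. Since $x>(1-t)a_1+tb_1$, no two different solutions give the same point $(u,v)$. So $L(t,x)$ contains no singular point for $x\ge E$.

Near a bulk point or a regular edge, the solutions in the $J_l$ are analytic in $(t,z)$. Let $v_1,\dots,v_{q-1}$ be the values of $v$ at them. We define analytic functions $P_l^+$ and $g^+$, real for real $z$, by
\[
\sum_l\frac{P_l^+}{v-b_l}=\frac{\prod_j(v-v_j)}{\prod_l(v-b_l)},\qquad g^+=\sum_lb_lP_l^+=\sum_lb_l-\sum_jv_j.
\]
The functions $P_k^-$ and $g^-$ are defined in the same way from the $I_k$.

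Let $\zeta^-\in\HH$ and $\zeta^+\notin\HH$ be the two remaining solutions for $z\in\HH$. The residues of $H^+$ give $(1-t)C_l^+=P_l^+(v(\zeta^+)-b_l)$. Summing over $l$, we get $(1-t)m=v(\zeta^+)-g^+$, and so
\begin{equation}\label{carleman}
C_l^+-P_l^+m=P_l^+\,\frac{g^+-b_l}{1-t}.
\end{equation}
In particular $\nu_l^+=P_l^+\mu$ near the point. Similarly $tm=u(\zeta^-)-g^-$. Hence, with
\begin{equation}\label{Theta}
V=\frac{z-g^-}t+\frac{z-g^+}{1-t},\qquad\text{we have}\qquad \Theta:=2m-V=\frac{u(\zeta^-)-u(\zeta^+)}t.
\end{equation}
At a bulk point $\Theta(E+i0)=-2\pi i\rho_t(E)$. At a regular right edge $\Theta^2$ is analytic with a simple zero, so
\begin{equation}\label{Thetaedge}
\Theta(z)=-2c_E\sqrt{z-E}\,(1+O(z-E)),\qquad c_E>0,
\end{equation}
where the last factor is analytic and real on $\R$.

\begin{lemma}\label{lem:limitK}
Let $\chi(x)$ be smooth and supported near a bulk point or regular edge. Put $f=\chi P_l^+$. Then for real $x$,
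\[
\partial_tf+\frac{g^+-x}{1-t}f'+\int f[x,x,\cdot]\,d\mu=\frac{b_l-x}{1-t}\chi'P_l^++\int\chi[x,x,\cdot]\,d\nu_l^+.
\]
\end{lemma}

\begin{proof}
Multiplying \eqref{carleman} by $\chi(x)$ gives $\int\chi[x,\cdot]\,d\nu_l^+-\int f[x,\cdot]\,d\mu=f(g^+-b_l)/(1-t)$. After differentiating in $x$, the claim reduces to
\[
\Big(\partial_t+\frac{b_l-x}{1-t}\partial_x\Big)P_l^+=\frac{\partial_xg^+}{1-t}P_l^+.
\]
This holds because $P_l^+$ is a constant times $\prod_j(b_l-v_j)$, and each $v_j$ satisfies $\partial_tv_j+\frac{v_j-x}{1-t}\partial_xv_j=0$. The last equation says that $v_j$ is constant along $x=z_t(\zeta)$ for fixed $\zeta$.
\end{proof}

\section{Estimates near a bulk point or a regular edge}\label{sec:local}

We restore the stars and write $\delta X=X-X^*$. Let $\eps=\eps_n\to0$. For deterministic $Y$, we write $X\prec Y$ if $\|X\|_r\le C_{r,\gamma}\eps^{-\gamma}Y$ for all $r\ge1$ and $\gamma>0$. Given an integer $M$, put
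\[
\cN_t=\frac1n+\max_{\nu=\nu_k^-,\nu_l^+}\ \sup_{\|f\|_{C^M(\R)}\le1}\Big|\int f\,d\langle\delta\nu\rangle_t\Big|.
\]
In this section we assume, for some fixed $M$ and $j$, that
\begin{equation}\label{hypN}
\cN_t\prec\Lambda\quad\text{for }t\in(0,1),\qquad\text{where }\Lambda\ge\eps^j.
\end{equation}
We fix a bulk point or a regular right edge $(t_0,E)$. At an edge we also assume that, for $t$ near $t_0$, some interval $I'$ around $E$, and all $\gamma,D>0$,
\begin{equation}\label{hypO}
\PP\big(y_1(t)\in I',\ \operatorname{dist}(y_1(t),\supp\rho_t)>\eps^\gamma\big)\le C\eps^D.
\end{equation}
In the bulk this condition is void.

\subsection{The maximum principle}

Let $d_i$ be the largest of the numbers $|P_{il}^+-P_l^{+*}(t,y_i)|$ and $|P_{ik}^--P_k^{-*}(t,y_i)|$.

\begin{proposition}\label{prop:max}
There is an interval $I$ around $E$ such that $1_{y_1\in I}\,d_1\prec\Lambda$ at time $t_0$.
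\end{proposition}

\begin{proof}
By time reversal it suffices to treat the sign $+$. Let $\chi$ be a smooth cutoff supported in a small interval around $E$, and put
\[
W_i=\chi(y_i)\big(P_{il}^+-P_l^{+*}(t,y_i)\big),\qquad
\tilde d_i=1_{y_i\in\supp\chi}\max_{l'}|P_{il'}^+-P_{l'}^{+*}(t,y_i)|.
\]
Subtract the two formulas of Lemma~\ref{lem:K}, with $f=\chi P_l^{+*}$, and use Lemma~\ref{lem:limitK}. This gives
\begin{align*}
\cK W_i={}&\frac{b_l-y_i}{1-t}\chi'\,(P_{il}^+-P_l^{+*})-\frac{g_i^+-g^{+*}}{1-t}f'\\
&+\int\chi[y_i,y_i,\cdot]\,d\langle\delta\nu_l^+\rangle_t-\int f[y_i,y_i,\cdot]\,d\delta\mu+O(1/n).
\end{align*}
Hence $|\cK W_i|\le C(\tilde d_i+\cN_t)$.

Let $r$ be even and $\Psi=\frac1n\sum_iW_i^r$. By convexity and \eqref{K},
\[
(\partial_t+\cG)\Psi\ge\frac rn\sum_iW_i^{r-1}\cK W_i+\frac r{2n^2}\sum_{i\ne i'}\frac{(W_i^{r-1}-W_{i'}^{r-1})(W_i-W_{i'})}{(y_i-y_{i'})^2}.
\]
Every term of the double sum is non-negative. So we may replace the kernel by the smaller one $k(y_i-y_{i'})$, where $k(x)=(x^2+\eps^{2\gamma})^{-1}$ and $\gamma>0$ is small. This kernel is smooth, and $\chi\nu_l^{+*}=f\mu^*$. Therefore
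\[
\frac1n\sum_{i'}k(y_i-y_{i'})(W_i-W_{i'})=W_i\int k(y_i-y)\,d\mu^*(y)+O(\eps^{-\gamma(M+2)}\cN_t).
\]
If $y_i\in\supp\chi$ is within $\eps^\gamma$ of $\supp\rho_t$, then the integral is at least $2\kappa$, where $\kappa=c\,\eps^{-\gamma/2}$. Here we use that the density vanishes at worst like a square root.

We take expectations, and use exchangeability, \eqref{hypO} and Young's inequality. With $Z=\tilde d_1+\eps^{-\gamma(M+2)}\cN_t$ we get
\[
\frac d{dt}\E W_1^r\ge r\kappa\,\E W_1^r-C\kappa\big(\kappa^{-r}\E Z^r+\eps^D\big).
\]
Integrate over $[t,t+c']$, with $c'$ small and fixed. The function $W_1$ is bounded, and $e^{-c'\kappa}$ is smaller than any power of $\eps$. So
\[
\|W_1(t)\|_r\le C\kappa^{-1}\sup_{t\le s\le t+c'}\|\tilde d_1(s)\|_r+C\eps^{-\gamma(M+3)}\Lambda.
\]
We apply this $\lceil2j/\gamma\rceil$ times, with nested cutoffs and time intervals that all lie in one fixed neighbourhood of $(t_0,E)$. The result is $\|1_{y_1\in I}\tilde d_1\|_r\le C\eps^{-\gamma(M+3)}\Lambda$, and $\gamma$ is arbitrary.
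\end{proof}

\subsection{The quadratic equation}

We work at time $t_0$, with $z\in\HH$ in a small fixed neighbourhood of $E$. The functions $V$ and $\Theta$ are the deterministic ones from \eqref{Theta}. Put
\[
Y=\delta m\,(\delta m+\Theta)=(m-V/2)^2-\Theta^2/4,\qquad
X=\min(|\delta m|,|\delta m+\Theta|),\qquad \iota=|\Im\Theta|.
\]

\begin{lemma}\label{lem:quad}
\begin{enumerate}
\item[\rm(a)] There is a random variable $\cR$ such that, for $\phi$ as in Lemma~\ref{lem:loop},
\begin{equation}\label{quad}
\E[(Y-\cR)\phi]=-\frac1{\theta n^2}\E\sum_i\Big[\frac{(1-\theta)\phi}{(z-y_i)^2}+\frac{\partial_i\phi}{z-y_i}\Big],
\end{equation}
and $\|\cR\|_r\le C\eps^{-\gamma}\Lambda(1+\eta^{-1/2}\|\Im m\|_r^{1/2})$ for all $r$ and $\gamma$.
\item[\rm(b)] We have $|\Im m|\le C\iota+X$. For even $r$, the number $\cX=\|X\|_r$ satisfies
\begin{equation}\label{moment}
\cX\le C\sqrt{\frac{\iota+\cX}{|\Theta|+\cX}}\,\Big(\frac1{n\eta}+\frac{\eps^{-\gamma}\Lambda}{\sqrt{\eta|\Theta|}}\Big).
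\end{equation}
\item[\rm(c)] If $\Re z=E$, then $\|\delta m\|_r\le C\big((n\eta)^{-1}+\eps^{-\gamma}\Lambda(\eta|\Theta|)^{-1/2}\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $V_i=(y_i-g_i^-)/t+(y_i-g_i^+)/(1-t)$. Then $\langle\sum_{k,l}\cS_{kl}\rangle_t=m^2-\frac1n\sum_iV_i/(z-y_i)$. Take a cutoff $\chi$ supported in $I$ and equal to $1$ near $E$. We write
\begin{align*}
\frac1n\sum_i\frac{V_i}{z-y_i}={}&V(z)m(z)+\int\frac{\chi(y)V(y)-V(z)}{z-y}\,d\mu(y)\\
&+\frac1n\sum_i\frac{(1-\chi(y_i))V_i}{z-y_i}+\frac1n\sum_i\frac{\chi(y_i)(V_i-V(y_i))}{z-y_i}.
\end{align*}
The second and third terms are integrals of uniformly smooth bounded functions against $\mu$ and $\langle\nu^\pm\rangle_t$. So they are within $C\cN_t$ of their limits. By the Cauchy--Schwarz inequality, the last term is at most $C(\frac1n\sum_i1_{y_i\in I}d_i^2)^{1/2}(|\Im m|/\eta)^{1/2}$.

The same decomposition holds for the limiting measures, without the last term, and there the total equals $(m^*)^2$. Subtracting, we get $\langle\sum\cS_{kl}\rangle_t=Y-\cR$. The bound on $\cR$ follows from Proposition~\ref{prop:max}, and \eqref{quad} is \eqref{loop}.

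(b) The two zeros of $Y$ as a polynomial in $m$ are $(V\pm\Theta)/2$. We have $|\Im V|\le C\eta$. Also $\iota\ge c$ in the bulk, and $\iota\ge c\eta/|\Theta|$ at an edge. This gives $|\Im m|\le C\iota+X$.

Now take $\phi=Y^{r/2-1}\bar Y^{r/2}$ in \eqref{quad}. We use $\partial_iY=(2\delta m+\Theta)/(n(z-y_i)^2)$ and $\frac1n\sum_i|z-y_i|^{-2}=|\Im m|/\eta$. H\"older's inequality gives
\[
\|Y\|_r\le C\|\cR\|_r+\frac C{n\eta}\Big(\|\Im m\|_r+\|\Im m\|_r^{1/2}\|2\delta m+\Theta\|_r^{1/2}\Big).
\]
Since $|Y|\ge X(|\Theta|+X)/3$ and $|2\delta m+\Theta|\le|\Theta|+2X$, this implies \eqref{moment}.

(c) For $\Re z=E$ we have $\Im(V-\Theta)\ge c|\Theta|$, while $\Im m<0$. So $|\delta m+\Theta|\ge c|\Theta|/2$, and hence $|\delta m|\le CX$. Now use \eqref{moment}.
\end{proof}

\section{Proof of Theorem \ref{thm:global}}\label{sec:boot}

Only part (b) remains. Let $N=pq$ and $K=2(p+q)(N+1)+K_0+1$. We call $\eps\to0$ \emph{admissible} if $\eps^K\ge n^{-1/5}$ and $\|\delta\Pi\|_r\le C_r\eps^K$ for all $r$. In this section $\eps$ is admissible, and $\eta\ge c\eps$ for an arbitrary fixed $c>0$.

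\subsection{Linearization}

Put $\cE_{kl}(t,z)=\cS_{kl}-\delta C_k^-\,\delta C_l^+$. Subtracting the limit from \eqref{fact} gives
\begin{equation}\label{lin}
\delta Q^-Q^{+*}+Q^{-*}\delta Q^+
=\sum_{k,l}\big(t(1-t)\cE_{kl}-\delta\Pi_{kl}\big)\prod_{k'\ne k}(u-a_{k'})\prod_{l'\ne l}(v-b_{l'})
\end{equation}
on $L(t,z)$. By \eqref{sep}, the resultant of $Q^{-*}$ and $Q^{+*}$ on this line has modulus at least $c\eta^N$. Solving the Sylvester system \eqref{lin}, we obtain:
\begin{enumerate}
\item[(L1)] Each $\delta C^\pm(t,z)$ is a linear combination of the entries of $\delta\Pi$ and $\cE(t,z)$, with deterministic coefficients $O(\eta^{-N})$.
\end{enumerate}

We also need an a priori bound.

\begin{lemma}\label{lem:apriori}
For all $r$ we have $\|\delta C^\pm(t,z)\|_r\le C_r\eps^{N+1}$.
\end{lemma}

\begin{proof}
Consider the vertical segment from $z$ up to a large fixed height. By Lemma~\ref{lem:loop}(b), Cauchy's formula and admissibility, we have $|\delta\Pi|+|\cS_{kl}|\le\eps^{K/2}$ on the whole segment, except with probability $O(\eps^D)$ for every $D$. On this event, the roots of $Q^-Q^+$ on the line can be matched with those of $Q^*$ up to an error $C\eps^{K/(2(p+q))}\le C\eps^{N+1}$.

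By \eqref{sep}, they form two groups, on either side of the strip $\eta/3\le\Im u\le2\eta/3$. At the top of the segment the lower group consists of the roots of $Q^-$. By continuity this remains so on the whole segment. This gives the bound on the event. Off the event we use $|\delta C^\pm|\le2/\eta$.
\end{proof}

\subsection{The values at the nodes}

Take $(t,z)=(t_{kl},z_{kl})$, where $z_{kl}=x_{kl}+i\eps$; see Lemma~\ref{lem:nodes}(b). Regard both sides of \eqref{lin} as polynomials in $u$, and let $R$ be the right-hand side. The coefficient of $u^{p-1}$ in $\delta Q^-$ is $-t\,\delta m$. Lagrange interpolation at the roots $u_j$ of $Q^{-*}$ gives
\[
-t\,\delta m=\sum_{j=1}^p\frac{R(u_j)}{(Q^{-*})'(u_j)\,Q^{+*}(u_j)}.
\]

At $z=x_{kl}$ the $p+q$ roots are distinct, except for the two that come from $I_k$ and $J_l$ and meet at the node. These two move with velocities $u'/z_t'$ of opposite signs. So one denominator has exact order $\eps$, and the corresponding point is within $O(\eps)$ of $N_{kl}$. All other denominators are bounded away from zero.

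It follows that $\delta H(N_{kl})$ is a linear combination, with bounded deterministic coefficients, of $\eps\,\delta m$ and the entries of $\eps\,\delta\Pi$ and $\cE$. The row and column sums of $\delta\Pi$ are deterministic and $O(1/n)$. By Lemma~\ref{lem:nodes}(a), the terms $\eps\,\delta\Pi$ can be absorbed for small $\eps$. We obtain:
\begin{enumerate}
\item[(L2)] Up to a deterministic $O(1/n)$, each entry of $\delta\Pi$ is a linear combination, with bounded deterministic coefficients, of the quantities $\eps\,\delta m(t_{kl},z_{kl})$ and the entries of the matrices $\cE(t_{kl},z_{kl})$.
\end{enumerate}
The factor $\eps$ in front of $\delta m$ is the gain that drives the induction below.

\subsection{The induction}

\begin{proposition}\label{prop:induct}
Let $\Lambda_j=\eps^{j/2}+\eps^{-4}/n$. For each $j\ge0$ we have
\begin{equation}\label{induct}
\langle\delta C^\pm(t,z)\rangle_t\prec\eta^{-N}\Lambda_j,\qquad \E\,\delta\Pi\prec\Lambda_j,
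\end{equation}
and $\cN_t\prec\Lambda_j$ if $M$ is large enough in terms of $j$.
\end{proposition}

\begin{proof}
For $j=0$, \eqref{induct} is trivial. Assume that it holds for $j$.

\emph{Step 1: smooth statistics.} For $f$ supported in a fixed interval, the Helffer--Sj\"ostrand formula bounds $|\int f\,d\langle\delta\nu\rangle_t|$ by $C\|f\|_{C^M}\int\eta^{M-1}|\langle\delta C\rangle_t|\,dA(z)$, where the integral is over a fixed rectangle. The part $\eta<\eps$ contributes $O(\eps^{M-1})$.

For general $f$, take a cutoff $\chi$ equal to $1$ on $\supp\rho_t$. The part $(1-\chi)f$ contributes at most $\|f\|_\infty|\int\chi\,d\delta\mu|$. Hence $\cN_t\prec\Lambda_j$ for large $M$. So \eqref{hypN} holds, and Lemma~\ref{lem:quad}(c) at the bulk points $(t_{kl},x_{kl})$ gives
\begin{equation}\label{gain}
\eps\,\delta m(t_{kl},z_{kl})\prec\frac1n+\eps^{1/2}\Lambda_j\prec\Lambda_{j+1}.
\end{equation}

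\emph{Step 2: smooth weights.} Let $r\ge2$ have conjugate exponent $r'$. Let $\psi=\psi(y(s'))$ be a smooth symmetric function of the positions at some time $s'$, with
\begin{equation}\label{weight}
\|\psi\|_{r'}\le1,\qquad \E|\nabla\psi|\le C\sqrt n\,\eps^{-3/2}.
\end{equation}
By \eqref{loop}, $|\E[\psi\,\cS_{kl}(t,z)]|\le C\eps^{-4}/n$.

Next consider $\E[\psi\,\delta C_k^-\delta C_l^+]$. If $s'\ge t$, the Markov property at time $t$ allows us to replace $\delta C_k^-$ by $\langle\delta C_k^-\rangle_t$. If $s'\le t$, we do the same with $\delta C_l^+$. By \eqref{induct} and Lemma~\ref{lem:apriori}, the expectation is $\prec\eps^{-N}\Lambda_j\,\eps^{N+1}$. Thus $\E[\psi\,\cE_{kl}]\prec\Lambda_{j+1}$. With (L2), \eqref{gain} and (L1) we get
\begin{equation}\label{weighted}
\E[\psi\,\delta\Pi]\prec\Lambda_{j+1},\qquad \E[\psi\,\delta C^\pm(t,z)]\prec\eta^{-N}\Lambda_{j+1}.
\end{equation}
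The choice $\psi=1$ gives the bound on $\E\,\delta\Pi$.

\emph{Step 3: arbitrary weights.} Let $\phi=\phi(y(s))$ be real, smooth, symmetric and compactly supported, with $\|\phi\|_{r'}\le1$. For $s'>s$ put $\psi_{s'}=\langle\phi\rangle_{s'}$. This function is space-time harmonic for the reversed bridge. So with $G(x)=(1+x^2)^{r'/2}$,
\[
\frac d{ds'}\E G(\psi_{s'})=-\frac1{2\theta n}\E\big[G''(\psi_{s'})|\nabla\psi_{s'}|^2\big].
\]
Since $0\le\E G(\psi_{s'})\le C$, there is $s'\in(s,s+\eps^3)$ with $\E[G''(\psi_{s'})|\nabla\psi_{s'}|^2]\le Cn\eps^{-3}$. As $1/G''(x)\le C(1+|x|)$, the Cauchy--Schwarz inequality shows that $\psi=\psi_{s'}$ satisfies \eqref{weight}.

By the Markov property, $\E[\phi\,\delta C_l^+(s+\eps^3,z)]=\E[\psi\,\delta C_l^+(s+\eps^3,z)]$. So \eqref{weighted} and duality give
\begin{equation}\label{later}
\langle\delta C_l^+(s+\eps^3,z)\rangle_s\prec\eta^{-N}\Lambda_{j+1}.
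\end{equation}

\emph{Step 4: removing the time shift.} Put $\hat C=\langle C_l^+(t,z)\rangle_t$. Sum the second formula of Lemma~\ref{lem:K} over $i$, with $\chi(y)=1/(z-y)$. The exchange terms in \eqref{K} cancel, and we get
\[
(\partial_t+\cG)\hat C=\frac{(z-b_l)\partial_z\hat C+\hat C}{1-t}-\hat C\,\partial_zm+O\Big(\frac1{n\eta^3}\Big).
\]
Letting $n\to\infty$ shows that $C_l^{+*}$ satisfies the same equation, without $\cG$ and without the error term. By \eqref{induct} and Cauchy's estimate, the two right-hand sides differ by a quantity that is $\prec\eta^{-N-2}\Lambda_j$. So \eqref{later} changes by $\prec\eps\,\eta^{-N}\Lambda_j$ when $s+\eps^3$ is replaced by $s$. This proves \eqref{induct} for $j+1$ and the sign $+$. The other sign follows by time reversal.
\end{proof}

\subsection{Conclusion}

By Lemma~\ref{lem:Pi}, the choice $\eps^K=|\E\,\delta\Pi|+n^{-1/5}$ is admissible. With it, Proposition~\ref{prop:induct} gives $|\E\,\delta\Pi|\le C\eps^{2K}+Cn^{-1/2}$. Since $\E\,\delta\Pi\to0$, this forces $|\E\,\delta\Pi|\le Cn^{-2/5}$.

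Hence $\eps=n^{-c}$ is admissible for every $c\in(0,1/(5K)]$. For large $j$ and $M$, Proposition~\ref{prop:induct} now gives
\begin{equation}\label{final}
\cN_t\prec n^{-1+4c}.
\end{equation}
Since $c$ is arbitrarily small, Theorem~\ref{thm:global}(b) follows. \qed

\section{Proofs of Theorems \ref{thm:bulk} and \ref{thm:edge}}\label{sec:univ}

We fix $\eps=n^{-c}$ with $c\le1/500$ admissible. Then \eqref{hypN} holds with $\Lambda=n^{-1+4c}$, and $\eps^{-\gamma}\Lambda\le n^{-0.99}$ for $\gamma\le1$.

\subsection{Absence of outliers}

\begin{lemma}\label{lem:out}
Let $(t_0,E)$ be a regular right edge. There is an interval $I'$ around $E$ such that, for $t$ near $t_0$ and all $\gamma,D>0$, the probability that $I'$ contains a particle at distance more than $n^{-\gamma}$ from $\supp\rho_t$ is $O(n^{-D})$. At the top edge, $I'$ may be taken to extend to $+\infty$. In particular \eqref{hypO} holds.
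\end{lemma}

\begin{proof}
We may assume that $\gamma$ is small. For real $y\notin\supp\rho_t$, define a linear map on $p\times q$ matrices by
\[
(\mathcal A(y)F)_{kl}=\Big(\frac{a_k-y}t+\frac{b_l-y}{1-t}\Big)F_{kl}+\sum_{k'}C_{k'}^{-*}(y)F_{k'l}+\sum_{l'}C_{l'}^{+*}(y)F_{kl'}.
\]
The matrix $(a_k\delta_{kk'}+tC_{k'}^{-*})$ has characteristic polynomial $Q^{-*}$, and similarly for the sign $+$. So the eigenvalues of $\mathcal A(y)$ are $((1-t)u+tv-y)/(t(1-t))$, where $u$ is a root of $Q^{-*}$ and $v$ is a root of $Q^{+*}$. Such an eigenvalue vanishes only if the two factors have a common root on $L(t,y)$.

Near a regular edge only one pair of roots comes close, and by \eqref{Thetaedge} its distance is comparable to the square root of the distance to the edge. Above the top edge there is no common root at all, and $\mathcal A(y)\sim-y/(t(1-t))$ at infinity.

Let $O\subset O'$ be intervals in this region, at distance at least $c'n^{-\gamma}$ from $\supp\rho_t$, such that $O'$ contains the $c'n^{-\gamma}$-neighbourhood of $O$. Take smooth cutoffs $f\ge1_O$ and $\psi\le1_{O'}$ on this scale, with values in $[0,1]$ and with $\psi=1$ on a neighbourhood of $\supp f$ of width comparable to $n^{-\gamma}$. Put $F=f\mathcal A^{-1}\mathbf1$, where $\mathbf1$ is the matrix of ones. Then $F$ and $F'$ are bounded by $n^{C\gamma}$.

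By conditional independence, the double sum in $\langle\cS_t(F)\rangle_t$ equals
\[
\sum_{k,l}\iint F_{kl}[y,y']\,d\langle\nu_k^-\rangle_t(y)\,d\langle\nu_l^+\rangle_t(y').
\]
Split each measure with $\psi$ and $1-\psi$. The part with two factors $1-\psi$ vanishes. The part with two factors $\psi$ is at most $n^{C\gamma}\mu(O')^2\le n^{C\gamma}\cN_t\,\mu(O')$. In the mixed parts the kernel is smooth in the variable that carries $1-\psi$. So we may replace that measure by its limit, with an error of the same size. What remains is
\[
\langle\cS_t(F)\rangle_t=\frac1n\sum_{i,k,l}P_{ik}^-P_{il}^+(\mathcal AF)_{kl}(y_i)+O\big(n^{C\gamma}\cN_t\,\mu(O')\big),
\]
and the main term equals $\int f\,d\mu$.

By \eqref{loop}, the expectation of the left-hand side is $O(n^{C\gamma-1}\E\mu(O'))$. With \eqref{final} we get $\E\mu(O)\le n^{-1/2}\E\mu(O')+O(n^{-D})$ for every $D$, provided that $\gamma$ is small. Iterating over a fixed number of nested intervals gives $\E\mu(O)=O(n^{-D})$ for every $D$.
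\end{proof}

\subsection{The microscopic loop equations}

A Nevanlinna function is called \emph{particle-generated} if its representing measure is a locally finite sum of unit point masses. It is extended to the lower half-plane by reflection. The next theorem is due to Bourgade and Huang \cite{BH} for rational $\beta$, and to Riabov \cite[Corollary 2.8 and Theorem 2.11]{Ri} for all $\beta>0$.

\begin{theorem}[\cite{BH,Ri}]\label{thm:char}
Let $s$ be a random particle-generated Nevanlinna function such that each $s(w)$ has all moments. Suppose that for all $j\ge0$ and all non-real $w,w_1,\dots,w_j$,
\[
\E\Big[\Big(s(w)^2+\frac{2-\beta}\beta s'(w)-e(w)\Big)\prod_{i=1}^js(w_i)
+\frac2\beta\sum_{i=1}^j\partial_{w_i}\frac{s(w)-s(w_i)}{w-w_i}\prod_{i'\ne i}s(w_{i'})\Big]=0.
\]
Then the poles of $s$ form $\mathrm{Sine}_\beta$ if $e(w)=-1$, and $\mathrm{Airy}_\beta$ if $e(w)=w$.
\end{theorem}

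Let $(t,E)$ be a bulk point or a regular right edge. By Lemma~\ref{lem:out}, the results of Section~\ref{sec:local} apply. Put $\ell=(\pi n\rho_t(E))^{-1}$ in the bulk and $\ell=(c_En)^{-2/3}$ at the edge, and define
\[
s_n(w)=-n\ell\Big(m(E+\ell w)-\frac{V(E)}2\Big)=\sum_i\frac1{\tilde x_i-w}+\frac{n\ell V(E)}2,\qquad \tilde x_i=\frac{x_i(t)-E}\ell.
\]
For $z=E+\ell w$ we have $n\ell(V(z)-V(E))\to0$ and $(n\ell\,\Theta(z))^2/4\to e(w)$, where $e(w)=-1$ in the bulk and $e(w)=w$ at the edge.

Lemma~\ref{lem:quad}(c) at $z=E+i\ell$ shows that all moments of $s_n(i)$ are bounded. A Nevanlinna function is bounded on compact sets by a constant times its modulus at $i$. So the $s_n$ are tight, with all moments locally bounded. Along a convergent subsequence the representing measures converge vaguely, and hence the limit $s$ is particle-generated.

Take $\phi=\prod_{i=1}^js_n(w_i)$ in \eqref{quad} and multiply by $(n\ell)^2$. By Lemma~\ref{lem:quad}(a), $(n\ell)^2\|\cR\|_r$ is $O(n^{-0.49})$ in the bulk and $O(n^{5/6-0.99})$ at the edge. The term $(n\ell)^2Y$ converges to $s(w)^2-e(w)$. On the right-hand side,
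\[
\ell^2\sum_i\frac1{(z-y_i)^2}=s_n'(w),\qquad
\ell^2\sum_i\frac{\partial_is_n(w')}{z-y_i}=\partial_{w'}\frac{s_n(w)-s_n(w')}{w-w'}.
\]
So $s$ satisfies the equations of Theorem~\ref{thm:char} for $w\in\HH$, and by conjugation for all non-real $w$. This proves Theorem~\ref{thm:bulk}. Since all edges are regular for all but finitely many $t$, and by \eqref{Thetaedge}, it also proves Theorem~\ref{thm:edge}(a). \qed

\subsection{The top path}

The top edge $E$ is regular at every $t$, so the rescaled points converge to $\mathrm{Airy}_\beta$. To prove Theorem~\ref{thm:edge}(b), it remains to show that $\tilde x_1$ is tight from above. By Lemma~\ref{lem:out}, with probability tending to one there is no particle above $E+c_0$, for any fixed $c_0>0$.

Let $z=E+\ell(\kappa+i\kappa^{-1/4})$ with $1\le\kappa\le c_0/\ell$. By \eqref{Thetaedge},
\[
n\eta|\Theta|\asymp\kappa^{1/4},\qquad n\eta\,\iota\asymp\kappa^{-1}.
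\]
In the bracket of \eqref{moment}, the ratio of the second term to the first is at most $Cn^{0.01}\eta^{1/4}\le C$. Hence $n\eta\cX\le C\sqrt{(\iota+\cX)/|\Theta|}$, which gives
\[
n\eta\cX\le C\sqrt{\frac\iota{|\Theta|}}+\frac C{n\eta|\Theta|}\le C\kappa^{-1/4}.
\]
By Lemma~\ref{lem:quad}(b) we obtain $\|n\eta\Im m(z)\|_{10}\le C\kappa^{-1/4}$.

A particle within $\eta$ of $\Re z$ makes $n\eta|\Im m(z)|\ge\frac12$. So such a particle exists with probability at most $C\kappa^{-5/2}$. We cover $[\kappa_0,c_0/\ell]$ by these windows, using $O(\kappa^{1/4})$ of them per unit length. This gives $\PP(\tilde x_1>\kappa_0)\le C\kappa_0^{-5/4}+o(1)$, and the proof of Theorem~\ref{thm:edge} is complete. \qed

\end{document}
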